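# On Sobolev extension domains of higher order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for $k\ge2$ the Sobolev $W^k_p$-extension domains in $\mathbf R^n$ admit no metric description: for every $p\in[1,\infty]$ this class fails to be invariant under bi-Lipschitz maps, even with constant close to $1$. Moreover, the exponents $p>n$ for which a given domain fails to be a $W^k_p$-extension domain can form an arbitrary compact subset of $(n,\infty)$. We then give an isocapacitary criterion valid for all domains, all $k$ and $1<p<\infty$. We deduce that extension of order $k$ implies extension of every higher order when $kp>n$.

*Math Subject Classification* 46E35

## 1. Introduction.

Let $n\ge2$, $k\in\mathbf N$ and $1\le p\le\infty$. For a domain $\Omega\subset\mathbf R^n$ we equip the Sobolev space $W^k_p(\Omega)$ with the norm $\sum_{|\beta|\le k}\|D^\beta f\|_{L_p(\Omega)}$. We call $\Omega$ a *$W^k_p$-extension domain* if
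$$W^k_p(\Omega)=W^k_p(\mathbf R^n)|_\Omega .$$
By the open mapping theorem, extensions can then be chosen with controlled norm. The basic problem of the subject, see [SZ], is to describe these domains. We study it for $k\ge2$ and for domains of arbitrary topology.

Lipschitz domains [St] and $(\varepsilon,\delta)$-domains [Jn] are extension domains for all $k$ and $p$. For $n<p<\infty$, Shvartsman [S2] obtained $W^k_q$-extension for all $k$ and all $q\ge p$ whenever nearby points $x,y\in\Omega$ are joined by curves $\gamma\subset\Omega$ with
$$\int_\gamma \operatorname{dist}(z,\partial\Omega)^{\frac{1-n}{p-1}}\,ds(z)\le C|x-y|^{\frac{p-n}{p-1}}. \tag{1.1}$$
The case $p=\infty$ is due to Whitney [W]. For bounded simply connected planar domains (1.1) is also necessary, for every $k$; see Buckley and Koskela [BK], Zobin [Z2], and Shvartsman and Zobin [SZ]. For such domains the case $k=1$, $p\le2$ is settled in [GLV, Jn, KRZ1, KRZ2].

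All these conditions are *metric*, meaning that bi-Lipschitz homeomorphisms of $\mathbf R^n$ preserve them. Hajłasz, Koskela and Tuominen [HKT] proved that the whole class of $W^1_p$-extension domains, $1<p\le\infty$, has this invariance. Our first main result shows that for $k\ge2$ no metric condition can be both necessary and sufficient.

**Theorem 1.1.** *Let $n\ge2$, $k\ge2$ and $\varepsilon>0$. There exist a bounded domain $\Omega\subset\mathbf R^n$ and a $(1+\varepsilon)$-bi-Lipschitz homeomorphism $\Phi$ of $\mathbf R^n$ such that, for every $p\in[1,\infty]$:*

*(i). $\Omega$ is a $W^l_p$-extension domain if and only if $l\ge k$.*

*(ii). $\Phi(\Omega)$ is not a $W^k_p$-extension domain.*

The closest earlier result is due to Zobin [Z1]. He constructed planar $W^k_\infty$-extension domains which are not $W^l_\infty$-extension domains for any $l<k$. We know of no earlier example of this kind with $p<\infty$, and of no earlier version of (ii).

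Our second main result concerns the exponent. Koskela [K] proved that if $p>n$ and $W^1_p(\Omega)$ embeds into $C^{0,1-n/p}(\overline\Omega)$, then $\Omega$ is a $W^1_q$-extension domain for all $q>p$. Thus for $k=1$ the admissible exponents $p>n$, if there are any, form a half-line. Nothing of this remains for $k\ge2$.

**Theorem 1.2.** *Let $n\ge2$, $k\ge2$, and let $Z\subset(n,\infty)$ be a nonempty compact set. There exists a bounded domain $\Omega\subset\mathbf R^n$ such that:*

*(i). For $n<p\le\infty$, $\Omega$ is a $W^k_p$-extension domain if and only if $p\notin Z$.*

*(ii). For every $p\in(n,\infty)$, including $p\in Z$, the space $W^k_p(\Omega)$ embeds into $C^{k-1,1-n/p}(\mathbf R^n)|_\Omega$.*

So the higher order extension property cannot be recognized from the Sobolev embedding, which tests one pair of points at a time. It can be recognized by testing finitely many cubes at a time.

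Let $Q=Q(x,r)$ be the closed cube with center $x$, side length $2r$ and sides parallel to the axes. We call $r=r_Q$ its radius. Let $\mathcal P_{k-1}$ be the space of polynomials of degree less than $k$, and put
$$\mathcal E_k(f;Q):=\inf_{P\in\mathcal P_{k-1}}\frac1{|Q|}\int_{Q\cap\Omega}|f-P|\,dx .$$
A *packing* $\mathcal Q$ is a finite family of pairwise disjoint cubes centered in $\Omega$, of radius at most $1$. Its *capacity* is
$$\operatorname{cap}_{k,p}(\mathcal Q;\Omega):=\inf\left\{\|f\|^p_{W^k_p(\Omega)}:\ \mathcal E_k(f;Q)\ge r_Q^k\ \text{ for all }Q\in\mathcal Q\right\}.$$
The domain is *regular* if $|Q|\le C|Q\cap\Omega|$ for all cubes centered in $\Omega$ of radius at most $1$.

**Theorem 1.3.** *Let $k\ge1$ and $1<p<\infty$. A domain $\Omega\subset\mathbf R^n$ is a $W^k_p$-extension domain if and only if it is regular and there is a constant $C$ such that, for every packing $\mathcal Q$,*
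$$\sum_{Q\in\mathcal Q}|Q|\le C\operatorname{cap}_{k,p}(\mathcal Q;\Omega). \tag{1.2}$$

This is an analytic condition of the isocapacitary type introduced by Maz'ya [M]. It amounts to a weak type bound for the sharp maximal function, whereas the criterion of [S1, HKT] requires the strong type bound. For $k=1$ another analytic criterion has recently been given by Mishra and Mohanta [MM].

We use Theorem 1.3 to determine the dependence on the order.

**Theorem 1.4.** *Let $1<p\le\infty$ and $kp>n$. Every $W^k_p$-extension domain in $\mathbf R^n$ is a $W^l_p$-extension domain for all $l\ge k$.*

Hence, for $p>n$, the set of admissible orders of a domain is either empty or of the form $\{k,k+1,\dots\}$. By Theorem 1.1 every such half-line occurs. Theorem 1.4 is false for $kp<n$ (Remark 5.4). We do not treat the case $kp=n$.

The planar domains in Theorems 1.1 and 1.2 are infinitely connected. For bounded simply connected planar domains, the following elementary statement covers the values of $(k,p)$ left out by the results quoted above. The case $(k,p)=(2,1)$ is due to Christ [Ch].

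**Proposition 1.5.** *Let $k\ge2$ and $1\le p\le2$. A bounded finitely connected planar domain is a $W^k_p$-extension domain if and only if each component of its boundary is a point or a quasicircle.*

We now outline the proofs. A function with small $k$-th derivatives is close to a polynomial on each Lipschitz subdomain, so such subdomains behave like rigid plates. In Section 2 we build "joints" out of plates connected by smaller joints. Extendability then reduces to an inequality for the polynomial jumps across the joints.

If many small joints connect two plates along a hyperplane $x_1=a$, the jump $(x_1-a)^{k-1}$ is cheap, and the plates can fold. Bending the hyperplane slightly prevents this, because values on a non-flat set determine a polynomial. The latter principle is familiar from Markov's inequality on closed sets [JW]. This gives Theorem 1.1 in Section 3.

In Section 4 we link the folds so that exactly one degree of freedom remains. From one generation of joints to the next, the size of this motion is multiplied by a number $\nu(p)$. Extension holds both for $\nu(p)<1$ and for $\nu(p)>1$, and it fails for $\nu(p)=1$.

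Theorems 1.3 and 1.4 are proved in Section 5. To pass from weak to strong type we average Lipschitz truncations over many levels, an idea of Keith and Zhong [KZ]. Section 6 contains the proof of Proposition 1.5.

## 2. Joints: Sobolev functions and their jumps.

The letters $C,c$ denote positive constants whose values may change from line to line. A *homothety* is a map $x\mapsto z+rx$ with ratio $r>0$. We write $\|\cdot\|_p$ for the $\ell_p$-norm of a finite family of numbers, $x=(x_1,x')$, and $\mathbf e_1=(1,0,\dots,0)$. In this section $k\ge1$, $p\in[1,\infty]$ and a norm $\|\cdot\|$ on $\mathcal P_{k-1}$ are fixed.

Let $\Pi_Xf$ be the $L_2(X)$-orthogonal projection of $f$ onto $\mathcal P_{k-1}$; it is defined for $f\in L_1(X)$. If $U$ is a bounded Lipschitz domain and $X\subset U$ is open and nonempty, the Poincaré inequality states that
$$\|f-\Pi_Xf\|_{W^k_p(U)}\le C\|\nabla^kf\|_{L_p(U)}. \tag{2.1}$$
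We also use Stein's theorem [St]: $W^k_p$-functions extend boundedly from a finite union of bounded Lipschitz domains with disjoint closures.

Put
$$K:=[-1,1]^n,\qquad A:=(2K)^\circ\setminus K,\qquad B:=(-2,2)\times(-\tfrac12,\tfrac12)^{n-1},\qquad A^\pm:=B\cap\{\pm x_1>1\}.$$
We call $A$ the *collar* and $A^\pm$ the *ports*. Since $n\ge2$, the collar is connected.

**Definition 2.1.** A *pattern* consists of the following objects.

(a). A finite connected directed graph, possibly with multiple edges, with two distinct *terminal* vertices $v^-,v^+$. An edge $e$ goes from $e^-$ to $e^+$.

(b). Homotheties $S_e(x)=z_e+rx$, one for each edge and with a common ratio, such that the cubes $S_e(3K)$ are pairwise disjoint and lie in $K^\circ$.

(c). Lipschitz domains $G_v$, called *plates*, one for each vertex. They have pairwise disjoint closures and lie in $Y:=(2K)^\circ\setminus\bigcup_eS_e(K)$. Their union $G$ satisfies
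$$G\cap A=A^-\cup A^+,\quad A^\pm\subset G_{v^\pm},\quad G\cap S_e(A)=S_e(A^-\cup A^+),\quad S_e(A^\pm)\subset G_{e^\pm}.$$

**Lemma 2.2.** *Suppose that the graph in (a) can be drawn in the plane with both terminals on the outer face. Then plates exist for every choice of homotheties as in (b).*

*Proof.* Draw the graph with polygonal edges in $K^\circ\cap(\mathbf R^2\times\{0\})$, and join $v^\pm$ to $\pm\mathbf e_1$ by arcs, without creating crossings. We may arrange that each edge contains a short segment traversed in the direction $\mathbf e_1$.

Center a very small cube $S'_e(K)$ on this segment, and delete the part of the drawing inside it. What remains is a disjoint union of trees, one for each vertex. Thickening the trees and adding the ports, we obtain plates for the homotheties $S'_e$.

Since $n\ge2$, we can shrink the cubes, move them one at a time along paths avoiding the others, and expand them again. This yields a smooth diffeomorphism, equal to the identity off a compact subset of $K^\circ$, which coincides with $S_e\circ(S'_e)^{-1}$ on $S'_e(2K)$. The images of the plates under it are as required. $\Box$

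The *joint* determined by patterns $\pi_1,\dots,\pi_d$ is defined recursively. It equals $B$ if $d=0$, and otherwise
$$T(\pi_1,\dots,\pi_d):=G\cup\bigcup_eS_e\big(T(\pi_2,\dots,\pi_d)\big),$$
where $G$ and $S_e$ belong to $\pi_1$. By induction, a joint $T$ is a domain in $(2K)^\circ$ with $T\cap A=A^-\cup A^+$. We call $d$ its *depth*.

A *word* of length $|w|=j\le d$ is a sequence $w=e_1\dots e_j$, where $e_i$ is an edge of $\pi_i$. Let $S_w:=S_{e_1}\circ\dots\circ S_{e_j}$, and let $\rho_w$ be its ratio. If $j<d$, put $G_w:=S_w(G)$ and $Y_w:=S_w(Y)$, with $G,Y$ taken from $\pi_{j+1}$. If $j=d$, put $G_w:=S_w(B)$ and $Y_w:=S_w((2K)^\circ)$.

The open sets $Y_w$ cover $(2K)^\circ$, and $T\cap Y_w=G_w$. The only nonempty intersections of two of them are $Y_w\cap Y_{we}=S_{we}(A)$.

For $P\in\mathcal P_{k-1}$ and $f\in W^k_p(T)$ define
$$|P|_w:=\rho_w^{\frac np-k}\|P\circ S_w\|,\qquad J_w:=\Pi_{S_w(A^+)}f-\Pi_{S_w(A^-)}f,$$
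$$t_w:=|J_w|_w,\qquad g_w:=\|\nabla^kf\|_{L_p(G_w)},\qquad t^{(j)}:=\|(t_w)_{|w|=j}\|_p .$$
We call $J_w$ the *jumps* of $f$. The families $(t_w)$ and $(g_w)$, taken over all words, are denoted by $t$ and $g$. Note that $\|g\|_p\le2\|\nabla^kf\|_{L_p(T)}$.

Replacing $f$ by $\rho_w^{n/p-k}f\circ S_w$ turns $w$ into the empty word $\emptyset$ and preserves these numbers. Hence an estimate relating $w$ to the words $we$ need only be proved for $w=\emptyset$.

Each construction below uses finitely many patterns. Constants may depend on these patterns, but never on the joint or its depth.

**Lemma 2.3.** *(i). Let $f\in W^k_p(T)$. If $|w|=d$, then $t_w\le Cg_w$. If $|w|<d$, there are $P_v\in\mathcal P_{k-1}$ such that*
$$P_{v^+}-P_{v^-}=J_w,\qquad |P_{e^+}-P_{e^-}-J_{we}|_{we}\le Cg_w,\qquad \rho_w^{\frac np-k}\|(f-P_v)\circ S_w\|_{W^k_p(G_v)}\le Cg_w .$$

*(ii). Conversely, let $J_w\in\mathcal P_{k-1}$ be given for all words. Suppose that for each $w$ with $|w|<d$ there are $P_v\in\mathcal P_{k-1}$ with $P_{v^+}-P_{v^-}=J_w$ and $P_{e^+}-P_{e^-}=J_{we}$. Then some $f\in W^k_p(T)$ has these jumps, is a polynomial on each plate, vanishes on $A^-$, and satisfies $\|\nabla^kf\|_{L_p(T)}\le Ct^{(d)}$.*

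*Proof.* (i). Rescale so that $w=\emptyset$. The first claim follows from (2.1) on $B$. For the second, put $P_{v^\pm}:=\Pi_{A^\pm}f$, and $P_v:=\Pi_{G_v}f$ for the other vertices. Then apply (2.1) on each plate.

(ii). Put $f=0$ on $A^-$ and $f=J_\emptyset$ on $A^+$. Suppose $f$ is already defined on the ports $S_w(A^\pm)$ by polynomials $P^\pm$ with $P^+-P^-=J_w$.

If $|w|<d$, add a common polynomial to the $P_v$ so that $P_{v^\pm}=P^\pm$, and put $f=P_v$ on $S_w(G_v)$. If $|w|=d$, put $f=P^-+(\psi\circ S_w^{-1})J_w$ on $G_w$. Here $\psi$ is a fixed smooth function equal to $0$ on $A^-$ and to $1$ on $A^+$. Only these last pieces contribute to $\nabla^kf$, and each has $g_w\le Ct_w$. $\Box$

Let $T_1,T_2,\dots$ be joints made from finitely many patterns. Put
$$H_i:=2K\setminus\Big(T_i\cup\big(\{\pm2\}\times(-\tfrac12,\tfrac12)^{n-1}\big)\Big),\qquad R_i(x):=2^{-i}\big(\mathbf e_1+\tfrac1{10}x\big).$$
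The sets $H_i$ are compact. The cubes $R_i(3K)$ are disjoint, lie in $D:=(0,2)\times(-1,1)^{n-1}$, and accumulate only at $0\in\partial D$. Therefore
$$\Omega:=D\setminus\bigcup_{i\ge1}R_i(H_i) \tag{2.2}$$
is a bounded domain.

**Proposition 2.4.** *Let $\Omega$ be given by (2.2).*

*(i). Suppose that $\|t\|_p\le C(t_\emptyset+\|g\|_p)$ for all $i$ and all $f\in W^k_p(T_i)$. Then $\Omega$ is a $W^k_p$-extension domain.*

*(ii). If $\Omega$ is a $W^k_p$-extension domain, then $\|t\|_p\le C\|\nabla^kf\|_{L_p(T_i)}$ for all large $i$ and all $f\in W^k_p(T_i)$ vanishing on $A^-\cup A^+$.*

*(iii). Let $n<p<\infty$, and let each pattern have at most $\frac12r^{1-n}$ edges, where $r$ is its ratio. Suppose that $\max_wt_w\le C(t_\emptyset+\|g\|_p)$ for all $i$ and all $f\in W^k_p(T_i)$. Then $W^k_p(\Omega)$ embeds into $C^{k-1,1-n/p}(\mathbf R^n)|_\Omega$.*

*Proof.* We first fill one set $H_i$. Let $f\in W^k_p((3K)^\circ\setminus H_i)$. Introduce an index $*$, regarded as the parent of the empty word, and put
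$$Y_*:=(3K)^\circ\setminus K,\qquad G_*:=Y_*\setminus H_i,\qquad g_*:=\|\nabla^kf\|_{L_p(G_*)}.$$
The set $G_*$ is a Lipschitz domain. By (2.1) and Stein's theorem, $t_\emptyset\le Cg_*$, and $f|_{G_*}$ has an extension $F_*$ with $\|\nabla^kF_*\|_{L_p(Y_*)}\le Cg_*$.

Similarly, $f|_{G_w}$ has an extension $F_w$ with
$$\|\nabla^kF_w\|_{L_p(Y_w)}\le C\Big(g_w+\sum_et_{we}\Big),$$
the sum being empty if $|w|=d$. Indeed, for $|w|<d$ the graph is connected, so Lemma 2.3(i) bounds every $|P_v-P_{v^-}|_w$ by the right-hand side. We then apply Stein's theorem to $(f-P_{v^-})\circ S_w$.

Fix $\varphi\in C_0^\infty((2K)^\circ)$ equal to $1$ near $K$. If $w'$ is the parent of $w$, put
$$F:=F_{w'}+(\varphi\circ S_w^{-1})(F_w-F_{w'})\quad\text{on }S_w(A).$$
At points lying in only one set $Y_w$, put $F:=F_w$. Then $F\in W^k_p((3K)^\circ)$ extends $f$. The difference $F_w-F_{w'}$ vanishes on $S_w(A^\pm)$, so (2.1) on the collar controls its lower derivatives by those of order $k$. Consequently,
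$$\|\nabla^kF\|_{L_p(3K)}\le C(g_*+\|g\|_p+\|t\|_p), \tag{2.3}$$
$$\|\nabla^kF\|_{L_p(Y_w)}\le C(g_*+\|g\|_p+\|t\|_\infty)\quad\text{for all }w,\text{ including }w=*. \tag{2.4}$$
Now let $f\in W^k_p(\Omega)$ have norm $1$. Applying this construction to each $f\circ R_i$, we obtain an extension $F\in W^k_{p,loc}(D)$.

(i). By (2.3) and the hypothesis, $\|\nabla^kF\|_{L_p(R_i(3K))}\le C\|\nabla^kf\|_{L_p(\Omega\cap R_i(3K))}$. Hence $\nabla^kF\in L_p(D)$. Since $D$ is a cube, $F$ belongs to $W^k_p(D)$ and extends to $\mathbf R^n$.

(iii). Call the sets $R_i(Y_w)$, including $R_i(Y_*)$, *regions*. By (2.4) and the hypothesis, the $L_p$-norm of $\nabla^kF$ over each region is at most $C$. We claim that for every cube $Q$ of radius $s$,
$$\int_{Q\cap D}|\nabla^kF|\,dx\le Cs^{n-n/p}. \tag{2.5}$$

Outside the regions $F=f$, and Hölder's inequality gives the required bound. The regions are homothetic copies of finitely many Lipschitz domains and have overlap at most $2$. So at most $C$ regions of diameter at least $s$ meet $Q$, and each contributes at most $Cs^{n-n/p}$.

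A region of diameter $\rho<s$, together with all its descendants, contributes at most $C\rho^{n-n/p}\sum_j2^{-j}$. Here we use the bound on the number of edges and $n-n/p>n-1$. It remains to sum over those regions of diameter less than $s$ which have no parent of diameter less than $s$. Those of the form $R_i(Y_*)$ have diameters in a geometric progression. The others have diameter comparable to $s$, and their convex hulls are disjoint cubes, so at most $C$ of these hulls meet $Q$. This proves (2.5).

By Morrey's lemma, (2.5) makes $\nabla^{k-1}F$ Hölder continuous of order $1-n/p$ on $D$. Thus $F$ extends from the cube $D$ to a function in $C^{k-1,1-n/p}(\mathbf R^n)$ of norm at most $C$.

(ii). Extend $f\circ R_i^{-1}$ by zero to $\Omega$, and then with controlled norm to $\mathbf R^n$. Scaling back, we obtain an extension $F$ of $f$ which vanishes on $3K\setminus2K$ and satisfies
$$\|\nabla^kF\|_{L_p(3K)}\le C\|\nabla^kf\|_{L_p(T_i)}+C2^{-i}\|F\|_{W^{k-1}_p((3K)^\circ)}.$$
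By (2.1), the last term can be absorbed when $i$ is large. Again by (2.1), $t_w\le C\|\nabla^kF\|_{L_p(S_w(A))}$. The collars $S_w(A)$ are disjoint, and (ii) follows. $\Box$

## 3. Flat and bent walls: failure of bi-Lipschitz invariance.

We use a large integer $b=b(n,k)$ and a large multiple $s$ of $k$, chosen after $b$. Put
$$M:=bs,\quad r:=\frac1{20M},\quad N:=Mb^{n-1},\quad m:=s^{n-1},\quad \Lambda:=b^{\frac{n-1}{k-3/2}},\quad \delta:=\Lambda r .$$
Thus $Nm=M^n$, and $\delta\to0$ as $s\to\infty$. We assume $\delta\le1$.

Consider the points $\zeta=i/(2M)$, $i\in\{0,\dots,M-1\}^n$. Two of them belong to the same *wall* if they have the same $i_1$ and the same residues of $i_2,\dots,i_n$ modulo $b$. There are $N$ walls, each with $m$ points. A wall $W$ lies in a hyperplane $x_1=a_W$.

Number the walls arbitrarily. Our graph has vertices $0,\dots,N$ and terminals $0$ and $N$. It has one edge $e$ from $j-1$ to $j$ for each point $\zeta_e$ of the $j$-th wall. Lemma 2.2 provides a pattern with this graph, ratio $r$ and centers $z_e=\zeta_e$. We call it the *flat pattern*.

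The points $\zeta_e$ have spacing $10r$. Hence there is $\psi\in C_0^\infty(K^\circ)$ with $|\nabla\psi|\le C(n,k)$ which equals the constant $(\zeta_e)_2^k$ on each cube $\zeta_e+3rK$. For small $\delta$, the map $\Theta(x):=x+\delta\psi(x)\mathbf e_1$ is a diffeomorphism which translates each of these cubes. It carries the flat pattern to a pattern with centers
$$z_e=\zeta_e+\delta(\zeta_e)_2^k\,\mathbf e_1 ,$$
which we call the *bent pattern*.

For a polynomial $P$, put $\|P\|_0:=\max_\beta|D^\beta P(0)|$. We apply Section 2 with the order $l$ in place of $k$, so that $|P|_e=r^{n/p-l}\|P\circ S_e\|$.

**Lemma 3.1.** *Let $b$ and $s$ be large enough. For each $l\ge k$ there is a norm on $\mathcal P_{l-1}$ such that, in the bent pattern, for all $p\in[1,\infty]$ and $P_0,\dots,P_N\in\mathcal P_{l-1}$,*
$$\|P_N-P_0\|\le\tfrac12\big\|\big(|P_{e^+}-P_{e^-}|_e\big)_e\big\|_p .$$

*Proof.* We first show that for every wall $W$ and every $P\in\mathcal P_{k-1}$,
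$$\|P\|_0\le\frac{C_1\delta^{1-k}}m\sum_{e\in W}|P(z_e)|,\qquad C_1=C_1(n,k). \tag{3.1}$$
Put $\widetilde P(x):=P(a_W+\delta x_1,x')$ and $R(x'):=\widetilde P(x_2^k,x')$. Then $P(z_e)=R(\zeta_e')$. The substitution $x_1=x_2^k$ sends distinct monomials of degree less than $k$ to distinct monomials. Therefore
$$\|P\|_0\le C\delta^{1-k}\|\widetilde P\|_0\le C\delta^{1-k}\int_{[0,1/2)^{n-1}}|R|\,dx'.$$
Divide $[0,\frac12)^{n-1}$ into $m$ equal half-open cubes. Each contains exactly one point $\zeta_e'$, $e\in W$. Since $\deg R\le k^2$, the corresponding Riemann sum approximates the integral with relative error at most $C(n,k)/s$. This gives (3.1).

Now let $P\in\mathcal P_{l-1}$. For $0\le j\le l-k$ put
$$\|P\|_{(j)}:=\max\{|D^\beta P(0)|:\ j\le|\beta|<j+k\}.$$
For $|\beta|=j$ we have $|D^\beta P(z_e)|\le r^{k-l}\|P\circ S_e\|_{(j)}$. Apply (3.1) to the Taylor polynomial of degree $k-1$ of $D^\beta P$ at $0$. We obtain
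$$\|P\|_{(j)}\le\frac{C_1\delta^{1-k}r^{k-l}}m\sum_{e\in W}\|P\circ S_e\|_{(j)}+C'\sum_{i>j}\|P\|_{(i)},$$
where $C'$ may depend on $l$ and $\delta$.

Define $\|P\|:=\sum_j(2C'+1)^j\|P\|_{(j)}$. When we sum the last inequality with these weights, its final terms add up to at most $\frac12\|P\|$. Hence
$$\|P\|\le\frac{2C_1\delta^{1-k}r^{k-n/p}}m\sum_{e\in W}|P|_e .$$

Apply this to $P_j-P_{j-1}$ on the $j$-th wall, sum over $j$, and use Hölder's inequality over all $M^n$ edges. This gives the required estimate with the constant
$$2C_1\delta^{1-k}r^{k-\frac np}m^{-1}M^{n-\frac np}\le2\cdot20^{n-1}C_1\Lambda^{1-k}b^{n-1}=2\cdot20^{n-1}C_1\Lambda^{-1/2}.$$
It is at most $\frac12$ for large $b$. $\Box$

Let $\mathcal X_l$ be the space of polynomials in $x_1$ alone of degree less than $l$. In the next lemma we use the norm $\|\cdot\|_0$.

**Lemma 3.2.** *Let $b$ be large enough. Consider either the bent pattern with $1\le l<k$, or the flat pattern with $l=k$. For every $J\in\mathcal X_l$ there are $P_0,\dots,P_N\in\mathcal X_l$ such that $P_N-P_0=J$ and, for all $p\in[1,\infty]$,*
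$$\big\|\big(|P_{e^+}-P_{e^-}|_e\big)_e\big\|_p\le\tfrac12\|J\|_0 .$$

*Proof.* In this proof constants depend only on $n$ and $k$. For each integer $0\le i<M/k$, the polynomials
$$\Big(x_1-\frac i{2M}-\frac j{2k}\Big)^{l-1},\qquad 0\le j<l,$$
form a basis of $\mathcal X_l$, with bounds independent of $i$. Each hyperplane involved carries $b^{n-1}$ walls. We thus obtain $N/k$ disjoint $l$-tuples of walls, each associated with such a basis. Expanding $kJ/N$ in each of these bases gives
$$J=\sum_Wc_W(x_1-a_W)^{l-1},\qquad|c_W|\le C\|J\|_0/N .$$

Let $P_j-P_{j-1}$ be the term corresponding to the $j$-th wall. For $e\in W$,
$$(P_{e^+}-P_{e^-})\circ S_e=c_Wr^{l-1}(x_1+\sigma_e)^{l-1},$$
where $|\sigma_e|\le\Lambda$ in the bent pattern and $\sigma_e=0$ in the flat one. Moreover, $M^{n/p}r^{n/p-1}N^{-1}\le20\,b^{1-n}$.

So the norm to be estimated is at most $Cb^{1-n}\Lambda^{k-2}\|J\|_0=C\Lambda^{-1/2}\|J\|_0$ in the bent case. In the flat case it is at most $Cb^{1-n}\|J\|_0$. $\Box$

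*Proof of Theorem 1.1.* Let $T_i$ be the joint of depth $i$ made from the bent pattern, and let $T_i'$ be the one made from the flat pattern. Let $\Omega$ and $\Omega'$ be the corresponding domains (2.2).

Let $l\ge k$. By Lemmas 2.3(i) and 3.1, every $f\in W^l_p(T_i)$ satisfies
$$t_w\le\tfrac12\|(t_{we})_e\|_p+Cg_w ,$$
where the first term is absent if $|w|=i$. Hence $\|t\|_p\le\frac12\|t\|_p+C\|g\|_p$. By Proposition 2.4(i), $\Omega$ is a $W^l_p$-extension domain.

Next consider $T_i$ with $l<k$, or $T'_i$ with $l=k$. Put $J_\emptyset=0$. Put $J_e=1$ on the first wall, $J_e=-1$ on the second, and $J_e=0$ on the others. Define the remaining jumps recursively by applying Lemma 3.2 to $J_w\circ S_w\in\mathcal X_l$.

Then $t^{(i)}\le2^{1-i}t^{(1)}$, and $t^{(1)}>0$ does not depend on $i$. Lemma 2.3(ii) gives a function vanishing on both ports, with $\|t\|_p\ge t^{(1)}$ and $\|\nabla^lf\|_{L_p}\le C2^{-i}$. By Proposition 2.4(ii), $\Omega$ is not a $W^l_p$-extension domain for $l<k$, and $\Omega'$ is not a $W^k_p$-extension domain.

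It remains to construct $\Phi$. Write $S'_e$ and $S_e$ for the flat and bent homotheties. Let $\Psi_0$ be the identity. Define $\Psi_i:=S_e\circ\Psi_{i-1}\circ(S'_e)^{-1}$ on $S'_e(2K)$, and $\Psi_i:=\Theta$ outside $\bigcup_eS'_e(K)$. The two definitions agree where both apply.

By induction, $\Psi_i$ is smooth, equals the identity outside $K$, and maps $T'_i$ onto $T_i$. Its differential differs from the identity by at most $C(n,k)\delta$ at every point.

Let $\Psi:=R_i\circ\Psi_i\circ R_i^{-1}$ on $R_i(K)$, and let $\Psi$ be the identity elsewhere. Then $\Psi(\Omega')=\Omega$, and $x\mapsto\Psi(x)-x$ is $C(n,k)\delta$-Lipschitz. For large $s$, the map $\Phi:=\Psi^{-1}$ is $(1+\varepsilon)$-bi-Lipschitz. $\Box$

## 4. Joints with one degree of freedom: exceptional exponents.

In this section $k\ge2$ and $n<p\le\infty$. Put $u_a(x):=(x_1-a)^{k-1}$ and $\gamma_j:=-j/(2k)$.

Given $N\ge2$, we define a directed graph whose edges $h$, called *hinges*, carry *positions* $a_h\in[-\frac12,\frac12]$. Its *spine* is a path $v_0\to v_1\to\dots\to v_N$ of hinges with position $0$. The terminals are $v_0$ and $v_N$. For each $0<i<N$ we add:

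- a vertex $v_i'$ and a hinge $v_i\to v_i'$ with position $\frac14$;
- a new path of $k-1$ hinges from $v_i'$ to $v_{i-1}$, with positions $\frac12,\gamma_1,\dots,\gamma_{k-2}$;
- a new path of $k-1$ hinges from $v_i'$ to $v_{i+1}$, with positions $\frac16,\gamma_1,\dots,\gamma_{k-2}$.

There are at most $2kN$ hinges. Drawing the added parts alternately above and below the spine shows that the graph is planar, with both terminals on the outer face.

**Lemma 4.1.** *There are numbers $c_h$ with $|c_h|\le C(k)/N$, equal to $1/N$ on the spine, which have the following property. Given real numbers $y_h$, polynomials $P_v$ satisfying $P_{h^+}-P_{h^-}=y_hu_{a_h}$ for all $h$ exist if and only if $(y_h)=\lambda(c_h)$ for some $\lambda\in\mathbf R$. In that case $P_{v_N}-P_{v_0}=\lambda u_0$.*

*Proof.* Such polynomials exist if and only if the signed sum of the $y_hu_{a_h}$ vanishes along every cycle. Each of the $2(N-1)$ new paths forms a cycle with the hinge $v_i\to v_i'$ and one hinge of the spine. These cycles form a basis of the cycle space.

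Each of them has $k+1$ distinct positions. Up to a factor, the corresponding polynomials $u_a$ satisfy exactly one linear relation. It is the $k$-th divided difference in $a$, with coefficients $\prod_{a'\ne a}(a-a')^{-1}$.

The ratio of the coefficient at $\frac14$ to the coefficient at $0$ equals $-\prod a/(a-\frac14)$, the product being over the other $k-1$ positions. Put $\kappa:=\prod_j\gamma_j/(\gamma_j-\frac14)\ne0$. The ratio is $-2\kappa$ for the cycle through $v_{i-1}$, and $2\kappa$ for the cycle through $v_{i+1}$. The latter cycle traverses its spine hinge backwards. So the two relations give
$$y_{v_iv_i'}=-2\kappa\,y_{v_{i-1}v_i},\qquad y_{v_iv_i'}=-2\kappa\,y_{v_iv_{i+1}} .$$
Thus the relations hold exactly when $y_h$ is constant along the spine and every other $y_h$ is a prescribed multiple of this constant. These multiples depend only on $k$. $\Box$

Number the hinges $h=0,1,2,\dots$. Replace each hinge $h$ by $k^{n-1}$ parallel edges, written $e\in h$, with centers
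$$z_e=\Big(a_h,\ \frac{j_2}{2k}+\frac h{4k^2N},\ \frac{j_3}{2k},\dots,\frac{j_n}{2k}\Big),\qquad 0\le j_2,\dots,j_n<k .$$
These points lie in $\frac12K$ and are $1/(4k^2N)$-separated in the maximum norm.

Let $\eta=\eta(n,k)>0$ be small. For every $r\le\eta/N$, Lemma 2.2 gives a pattern $\pi(r)$ with this graph, these centers and ratio $r$. It has at most $\frac12r^{1-n}$ edges. Put $c_e:=c_h$ for $e\in h$, and $\mathbf c:=(c_e)$.

Let $\|P\|$ be the largest absolute value of a coefficient of $P\in\mathcal P_{k-1}$. Define
$$[P]:=\operatorname{dist}(P,\mathbf Ru_0),\qquad[P]_w:=\rho_w^{\frac np-k}[P\circ S_w].$$
Thus $[P]$ is the largest absolute value of a coefficient other than that of $x_1^{k-1}$.

**Lemma 4.2.** *Let $\eta$ be small enough. Let $T=T(\pi(r_1),\dots,\pi(r_d))$, where the $r_j$ belong to a fixed finite subset of $(0,\eta/N]$. For every $f\in W^k_p(T)$ there are numbers $\epsilon_w\ge0$ such that $\|(\epsilon_w)\|_p\le C\|g\|_p$ and*
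$$\Big|\,t_{we}-r_j^{\frac np-1}|c_e|\,t_w\Big|\le\epsilon_w\qquad\text{whenever }|w|=j-1<d. \tag{4.1}$$

*Proof.* Fix a hinge $h$ of $\pi(r)$, and write $P\in\mathcal P_{k-1}$ as $\sum_{i<k}p_i(x')(x_1-a_h)^i$. The polynomial $p_{k-1}$ is constant. The others are determined by their values on the grid $\{z_e':e\in h\}$. Hence, with $C_2=C_2(n,k)$,
$$\operatorname{dist}(P,\mathbf Ru_{a_h})\le C\max_{e\in h}\max_{i\le k-2}|\partial_1^iP(z_e)|\le C_2r^{2-k}\max_{e\in h}[P\circ S_e]\le C_2\,r\max_{e\in h}[P]_e. \tag{4.2}$$
The last step uses $p>n$.

Assume that $C_2\eta\le\frac12$. Summing (4.2) along the spine gives, for arbitrary $P_v\in\mathcal P_{k-1}$,
$$[P_{v_N}-P_{v_0}]\le\tfrac12\max_e[P_{e^+}-P_{e^-}]_e .$$
Put $s_w:=[J_w]_w$. By Lemma 2.3(i), $s_w\le\frac12\|(s_{we})_e\|_p+Cg_w$, where the first term is absent if $|w|=d$. Therefore $\|(s_w)\|_p\le C\|g\|_p$. It suffices to prove (4.1) with $\epsilon_w=C\sigma_w$, where $\sigma_w:=g_w+\|(s_{we})_e\|_p$.

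Rescale so that $w=\emptyset$, and take $P_v$ from Lemma 2.3(i). Consider the finite-dimensional space of all families $(P_{h^+}-P_{h^-})_h$, with the seminorm
$$\sum_h\operatorname{dist}(P_{h^+}-P_{h^-},\mathbf Ru_{a_h}).$$
By Lemma 4.1, its kernel is the line spanned by $(c_hu_{a_h})$. By (4.2), its value on our family is at most $C\sigma_\emptyset$. Hence, for some $\lambda$,
$$\|J_\emptyset-\lambda u_0\|\le C\sigma_\emptyset,\qquad|J_e-\lambda c_eu_{a_h}|_e\le C\sigma_\emptyset\quad(e\in h).$$
Since $\|u_0\|=1$ and $|u_{a_h}|_e=r^{n/p-1}$, inequality (4.1) follows. $\Box$

*Proof of Theorem 1.2.* For $q\in Z$ define $r(q)$ by $r(q)^{1-n/q}=\|\mathbf c\|_q$. Since $\|\mathbf c\|_q\le C(n,k)N^{1/q-1}$, we have
$$r(q)\le C(n,k,Z)\,N^{-\frac{q-1}{q-n}}.$$
The minimum of $(q-1)/(q-n)$ over $Z$ exceeds $1$. So we can fix $N$ such that $r(q)\le\eta/N$ for all $q\in Z$, and also $\|\mathbf c\|_n<1$.

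Let $r'$ and $r''$ be the minimum and maximum of $r(q)$ on $Z$. For each $q\in Z$ define a sequence $r_j\in\{r',r''\}$: take $r_j=r'$ if $r_1\cdots r_{j-1}\ge r(q)^{j-1}$, and $r_j=r''$ otherwise. Then
$$r'/r''\le r_1\cdots r_j/r(q)^j\le r''/r'\qquad\text{for all }j. \tag{4.3}$$
As $q$ ranges over $Z$ and $d$ over $\mathbf N$, the joints $T(\pi(r_1),\dots,\pi(r_d))$ form a countably infinite family made from at most two patterns. Enumerate this family, and let $\Omega$ be the domain (2.2).

Put
$$\nu(p,q):=r(q)^{\frac np-1}\|\mathbf c\|_p .$$
By Hölder's inequality, $\log\nu(p,q)$ is a convex function of $1/p\in[0,1/n]$. It is negative at $1/n$ and vanishes at $1/q$. Hence $\nu(p,q)=1$ only for $p=q$.

Fix $p$ and a joint of our family, arising from some $q$ and $d$. Write $\nu=\nu(p,q)$ and $\mu_j:=r_j^{n/p-1}\|\mathbf c\|_p$. By (4.3),
$$c\,\nu^{j-i}\le\mu_{i+1}\cdots\mu_j\le C\nu^{j-i}\qquad(i\le j). \tag{4.4}$$
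By Lemma 4.2, $|t^{(j)}-\mu_jt^{(j-1)}|\le\alpha_j$, where $\|(\alpha_j)\|_p\le C\|g\|_p$. Iterating this in the two directions, we obtain
$$t^{(j)}\le C\nu^jt_\emptyset+C\sum_{i\le j}\nu^{j-i}\alpha_i, \tag{4.5}$$
$$t^{(j)}\le C\nu^{j-d}t^{(d)}+C\sum_{i>j}\nu^{j-i}\alpha_i. \tag{4.6}$$
Recall also that $t^{(d)}\le C\|g\|_p$ by Lemma 2.3(i).

*The case $p\notin Z$.* By compactness, $|\log\nu(p,q)|$ is bounded away from zero for $q\in Z$. Use (4.5) when $\nu<1$ and (4.6) when $\nu>1$. Young's inequality for sequences gives $\|t\|_p\le C(t_\emptyset+\|g\|_p)$, uniformly over the family. By Proposition 2.4(i), $\Omega$ is a $W^k_p$-extension domain.

*The case $p\in Z$.* Take the joints arising from $q=p$, so that $\nu=1$. Put $J_\emptyset:=u_0$. Whenever $J_w\circ S_w=\lambda u_0$, define $J_{we}$ for $e\in h$ by $J_{we}\circ S_w=\lambda c_eu_{a_h}$. Then $J_{we}\circ S_{we}$ is again a multiple of $u_0$, so the recursion continues.

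We have $t^{(j)}=\mu_1\cdots\mu_j$, which lies between $c$ and $C$ by (4.4). By Lemmas 4.1 and 2.3(ii), there is $f$ with these jumps and $\|\nabla^kf\|_{L_p}\le C$.

Let $\chi\in C_0^\infty(K^\circ)$ equal $1$ on the cubes $S_e(2K)$ of the first pattern. On the plates of that pattern $f$ does not depend on $d$, so $\|\nabla^k(\chi f)\|_{L_p}\le C$. The function $\chi f$ vanishes on both ports and has the same jumps as $f$ for $w\ne\emptyset$. Thus it has $\|t\|_p\ge c\,d^{1/p}$. Letting $d\to\infty$, we see from Proposition 2.4(ii) that $\Omega$ is not a $W^k_p$-extension domain.

*The embedding.* Let $n<p<\infty$ and $\omega:=\|\mathbf c\|_\infty/\|\mathbf c\|_p<1$. If $\nu\ge\omega^{-1/2}$, then (4.6) gives $\max_wt_w\le C\|g\|_p$. Otherwise $\omega\nu<\omega^{1/2}<1$. By (4.1),
$$\max_{|w|=j}t_w\le\omega\mu_j\max_{|w|=j-1}t_w+C\|g\|_p .$$
Iterating and using (4.4), we obtain $\max_wt_w\le C(t_\emptyset+\|g\|_p)$. Part (ii) now follows from Proposition 2.4(iii). $\Box$

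## 5. Extension from arbitrary domains: a criterion and the increase of order.

Let $\mathcal M$ be the centered Hardy–Littlewood maximal operator over cubes. Functions on $\Omega$ are extended by zero before $\mathcal M$ is applied. For $x\in\Omega$ put
$$f^\sharp(x):=\sup_{0<r\le1}r^{-k}\mathcal E_k(f;Q(x,r)),\qquad f^*:=f^\sharp+\mathcal Mf .$$
If $F$ extends $f$, the Poincaré inequality gives
$$\mathcal E_k(f;Q)\le\frac{Cr_Q^k}{|Q|}\int_Q|\nabla^kF|\,dx,\qquad\text{so that}\quad f^\sharp\le C\mathcal M(|\nabla^kF|). \tag{5.1}$$
We use two known results.

**Theorem 5.1.** *Let $1<p<\infty$.*

*(i). ([HKT]) Every $W^k_p$-extension domain is regular.*

*(ii). ([S1]) Let $\Omega$ be regular. A function $f\in L_p(\Omega)$ extends to $W^k_p(\mathbf R^n)$ if and only if $f^\sharp\in L_p(\Omega)$. The least norm of an extension is comparable to $\|f\|_{L_p(\Omega)}+\|f^\sharp\|_{L_p(\Omega)}$.*

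In [S1] the supremum is taken over all $r>0$. This makes no difference, since radii $r>1$ contribute at most $\mathcal Mf$.

The next lemma is a version of the truncation going back to Calderón and Zygmund [CZ]. It applies in particular to $\Omega=\mathbf R^n$.

**Lemma 5.2.** *Let $\Omega$ be regular, $f\in L_p(\Omega)$ and $\lambda>0$. There is $f_\lambda\in W^k_\infty(\mathbf R^n)$, of norm at most $C\lambda$, which equals $f$ almost everywhere on $X_\lambda:=\{x\in\Omega:f^*(x)\le\lambda\}$.*

*Proof.* For $x\in X_\lambda$ and $r>0$ choose $P_{x,r}\in\mathcal P_{k-1}$ with
$$\int_{Q(x,r)\cap\Omega}|f-P_{x,r}|\le\lambda r^k|Q(x,r)|,$$
taking $P_{x,r}=0$ for $r\ge1$. By regularity and the Remez inequality [BG],
$$\sup_Q|P|\le \frac C{|Q|}\int_{Q\cap\Omega}|P|$$
for $P\in\mathcal P_{k-1}$ and cubes $Q$ centered in $\Omega$ with $r_Q\le1$. Hence, if $x,y\in X_\lambda$, $r\le1$ and $y\in Q(x,r)$, then
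$$|D^\beta(P_{x,r}-P_{y,2r})(x)|\le C\lambda r^{k-|\beta|},\qquad|\beta|<k.$$

Taking $y=x$, we see that $P_{x,2^{-j}}$ converges to a polynomial $P_x$, with $|D^\beta(P_x-P_{x,2^{-j}})(x)|\le C\lambda2^{-j(k-|\beta|)}$ for $j\ge0$. It follows that, for $x,y\in X_\lambda$,
$$|D^\beta P_x(x)|\le C\lambda,\qquad|D^\beta(P_x-P_y)(x)|\le C\lambda|x-y|^{k-|\beta|}.$$
Moreover, $P_x(x)=f(x)$ at Lebesgue points. Whitney's extension theorem [St, Ch. VI] now gives $f_\lambda$. $\Box$

**Proposition 5.3.** *Let $1<p<\infty$ and let $\Omega$ be regular. Suppose that for all $f\in W^k_p(\Omega)$ and $\lambda>0$,*
$$\lambda^p\,|\{x\in\Omega:f^\sharp(x)>\lambda\}|\le C\|f\|^p_{W^k_p(\Omega)}. \tag{5.2}$$
*Then $\Omega$ is a $W^k_p$-extension domain.*

*Proof.* First suppose that $f$ has some extension in $W^k_p(\mathbf R^n)$. We show that it has one of norm at most $C\|f\|_{W^k_p(\Omega)}$.

Write $|\mathcal DF|:=\sum_{|\beta|\le k}|D^\beta F|$. By Theorem 5.1(ii) and the maximal theorem, we can choose an extension $F$ such that $g:=\mathcal M(|\mathcal DF|)$ satisfies
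$$\|g\|_{L_p(\mathbf R^n)}\le C\big(\|f\|_{L_p(\Omega)}+\|f^\sharp\|_{L_p(\Omega)}\big)<\infty. \tag{5.3}$$
By (5.1) and Lemma 5.2 on $\mathbf R^n$, there are functions $F_i$, $i\in\mathbf Z$, with $|\mathcal DF_i|\le C2^i$ and $F_i=F$ almost everywhere on $\{g\le2^i\}$. Their derivatives up to order $k$ also agree with those of $F$ almost everywhere on this set. In particular, $F_i\in W^k_p(\mathbf R^n)$.

Let $L$ be a large integer; the constants below do not depend on it. Put
$$V_j:=\frac1L\sum_{i=1}^LF_{j+i},\qquad h_j:=V_{j+L}-V_{j-L}.$$
Then, almost everywhere,
$$|\mathcal Dh_j|\le|\mathcal DF|\,\chi_{\{2^{j-L}<g\le2^{j+2L}\}}+\frac CL\sum_{i=j-L+1}^{j+2L}2^i\chi_{\{g>2^i\}}.$$
At each point the last sum is at most twice its largest term. Taking $p$-th powers, integrating over $\Omega$ and summing over $j$, we get
$$\sum_j\|h_j\|^p_{W^k_p(\Omega)}\le CL\|f\|^p_{W^k_p(\Omega)}+CL^{1-p}\|g\|_{L_p}^p. \tag{5.4}$$

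Next, $|\mathcal DV_{j-L}|\le C2^j$ and $|\mathcal D(F-V_{j+L})|\le Cg\chi_{\{g>2^{j+L}\}}$. Since $F=V_{j-L}+h_j+(F-V_{j+L})$, inequality (5.1) yields
$$f^\sharp\le C_02^j+(h_j|_\Omega)^\sharp+C\mathcal M\big(g\chi_{\{g>2^{j+L}\}}\big).$$
By (5.2) and the weak $(1,1)$ inequality for $\mathcal M$,
$$2^{jp}|\{f^\sharp>(C_0+2)2^j\}|\le C\|h_j\|^p_{W^k_p(\Omega)}+C2^{j(p-1)}\int_{\{g>2^{j+L}\}}g\,dx .$$
Summing over $j$ and using (5.4), we obtain
$$\|f^\sharp\|^p_{L_p(\Omega)}\le CL\|f\|^p_{W^k_p(\Omega)}+C\big(L^{1-p}+2^{-L(p-1)}\big)\|g\|^p_{L_p}.$$
Since $p>1$, inequality (5.3) lets us absorb the last term for large $L$. Theorem 5.1(ii) then gives the required extension.

Now let $f\in W^k_p(\Omega)$ be arbitrary. By (5.2) and the maximal theorem, $\lambda^p|\Omega\setminus X_\lambda|\le C\|f\|^p_{W^k_p(\Omega)}$. So the functions $f_\lambda$ of Lemma 5.2 are bounded in $W^k_p(\Omega)$.

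Fix $\varphi\in C_0^\infty(\mathbf R^n)$ equal to $1$ near $0$. The functions $\varphi(\cdot/j)f_j$, $j\in\mathbf N$, belong to $W^k_p(\mathbf R^n)$. Their restrictions to $\Omega$ are bounded in $W^k_p(\Omega)$ and converge to $f$ almost everywhere. By the first part, these restrictions have extensions which are bounded in $W^k_p(\mathbf R^n)$. A weak limit of a subsequence extends $f$. $\Box$

*Proof of Theorem 1.3.* Let $\Omega$ be an extension domain. It is regular by Theorem 5.1(i). Let $f$ be admissible for $\operatorname{cap}_{k,p}(\mathcal Q;\Omega)$, and let $F$ be an extension of $f$ with controlled norm. By (5.1) and Hölder's inequality, $|Q|\le C\int_Q|\nabla^kF|^p$ for each $Q\in\mathcal Q$. Summing over $Q$ gives (1.2).

Conversely, assume regularity and (1.2). Every point of $\{f^\sharp>\lambda\}$ is the center of a cube $Q$ with $r_Q\le1$ and $\mathcal E_k(f/\lambda;Q)\ge r_Q^k$. By Vitali's lemma, there is a countable disjoint family of such cubes whose fivefold dilates cover this set. The function $f/\lambda$ is admissible for each finite subfamily. Thus (1.2) implies (5.2), and Proposition 5.3 applies. $\Box$

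*Proof of Theorem 1.4.* It suffices to treat $l=k+1$. Let $f\in W^{k+1}_p(\Omega)$ be real-valued; we use its continuous representative. Let $F\in W^k_p(\mathbf R^n;\mathbf R^n)$ be an extension of $\nabla f$ with controlled norm. The difficulty is that $F$ need not be a gradient outside $\Omega$. To control the values of $f$, we shall apply the extension property to exponentials.

First let $p<\infty$, so that $\Omega$ is regular. Fix $Q=Q(x,r)$ with $x\in\Omega$ and $r\le1$. Choose $P\in\mathcal P_k$ such that $D^\beta(f-P)$ has mean zero on $Q\cap\Omega$ for all $|\beta|\le k$. Put
$$S:=\{y\in K^\circ:x+ry\in\Omega\},\qquad v(y):=(f-P)(x+ry),\qquad H(y):=r(F-\nabla P)(x+ry),$$
$$a:=r^{k+1}\Big(\frac1{|Q|}\int_Q|\nabla^kF|^p\Big)^{1/p}.$$

We have $H=\nabla v$ on $S$, and $|S|\ge c$. All derivatives of $H$ of order less than $k$ have mean zero on $S$. Repeated use of the first order Poincaré inequality gives $\|H\|_{W^k_p(K^\circ)}\le Ca$. Since $kp>n$, we have $\frac1p-\frac j{kp}<\frac{k-j+1}n$ for $1\le j\le k$. So the Sobolev embedding on $K^\circ$ yields
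$$\|\nabla^jv\|_{L_{kp/j}(S)}\le Ca,\qquad1\le j\le k. \tag{5.5}$$

Fix $\varphi\in C_0^\infty(K^\circ)$ equal to $1$ on $\frac12K$. Let $\tau>0$ satisfy $\tau a\le1$, and put $u:=\varphi e^{i\tau v}$. The derivatives of $e^{i\tau v}$ of order at most $k$ are bounded by sums of products $\prod_\mu|\tau\nabla^{j_\mu}v|$, with $j_\mu\ge1$ and $\sum j_\mu\le k$. By (5.5) and Hölder's inequality, $\|u\|_{W^k_p(S)}\le C$.

Scale $u$ back and extend it by zero to $\Omega$. Since $r\le1$, the resulting function has $W^k_p(\Omega)$-norm at most $Cr^{n/p-k}$. Extend its real and imaginary parts to $\mathbf R^n$ and rescale once more. We obtain a function $U$ with
$$U=u\ \text{ on }S,\qquad\|\nabla^kU\|_{L_p(K)}\le C. \tag{5.6}$$

As $|S|\ge c$, it follows that $\|U\|_{W^k_p(K^\circ)}\le C$. Since $kp>n$, the function $U$ is Hölder continuous with uniform constants. Hence there is $\theta\in(0,\frac12)$, independent of $f,x,r$ and $\tau$, such that
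$$|e^{i\tau v(y)}-e^{i\tau v(0)}|\le1\qquad\text{for all }y\in S\cap\theta K .$$
If $|v(y)-v(0)|>\pi a$, then $\tau=\pi/|v(y)-v(0)|$ is allowed and makes the left-hand side equal to $2$. Therefore
$$|v(y)-v(0)|\le\pi a\qquad\text{for all }y\in S\cap\theta K. \tag{5.7}$$

Thus $\mathcal E_{k+1}(f;Q(x,\theta r))\le\pi a$. Estimating radii between $\theta$ and $1$ by $\mathcal Mf$, we get
$$\sup_{0<\rho\le1}\rho^{-k-1}\mathcal E_{k+1}(f;Q(x,\rho))\le C\big(\mathcal M(|\nabla^kF|^p)(x)\big)^{1/p}+C\mathcal Mf(x).$$
This implies (5.2) for the order $k+1$, and Proposition 5.3 completes the case $p<\infty$.

Now let $p=\infty$. Take for $P$ the Taylor polynomial $T^k_xf$ of degree $k$ at $x$, and put $a:=r^{k+1}\|\nabla^kF\|_{L_\infty}$. Taylor's formula for $F$ gives (5.5), and (5.6) follows as before. The Taylor polynomial of $U$ of degree $k-1$ at $0$ is the constant $1$, so $|U(y)-1|\le C|y|^k$.

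Hence (5.7) holds again. It gives $|f(z)-T^k_xf(z)|\le C\|\nabla^kF\|_{L_\infty}|z-x|^{k+1}$ for $z\in\Omega\cap Q(x,\theta)$. For other $z\in\Omega$, a bound of the same order follows from $f\in W^{k+1}_\infty(\Omega)$. The corresponding estimates for the derivatives of $f$ hold because $\nabla f=F|_\Omega$. By Whitney's extension theorem, $f$ extends to $W^{k+1}_\infty(\mathbf R^n)$. $\Box$

**Remark 5.4.** Let $kp<n$. Take a bounded domain which coincides with $\{|x'|<|x_1|\}$ near $0$ and is Lipschitz elsewhere. Near $0$, extend a function separately from the two cones, and combine the extensions by a cutoff which is homogeneous of degree zero. Hardy's inequality
$$\||x|^{j-k}\nabla^jF\|_{L_p}\le C\|\nabla^kF\|_{L_p},\qquad j<k,\quad F\in W^k_p(\mathbf R^n),$$
shows that this is a $W^k_p$-extension domain. It is not a $W^l_p$-extension domain when $lp>n$, since a function equal to $0$ in one cone and to $1$ in the other has no continuous extension.

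## 6. Finitely connected planar domains.

A planar domain $\Omega$ is *linearly locally connected* if there is $c\ge1$ such that, for every disc $B(x,r)$:

- points of $\Omega\cap\overline B(x,r)$ can be joined in $\Omega\cap\overline B(x,cr)$;
- points of $\Omega\setminus B(x,r)$ can be joined in $\Omega\setminus B(x,r/c)$.

Gehring and Martio [GM] proved that a finitely connected planar domain has this property if and only if each boundary component is a point or a quasicircle. Such a domain is an $(\varepsilon,\delta)$-domain. We verify the property with test functions of a classical kind, cf. [GLV, Jn, Ch].

*Proof of Proposition 1.5.* Sufficiency follows from Jones' theorem [Jn]. Conversely, let $\Omega$ be a bounded $W^k_p$-extension domain. The embedding $W^k_p(\Omega)\subset W^{k-1}_p(\Omega)$ is compact, so (2.1) holds on $\Omega$. Hence every $f\in W^k_p(\Omega)$ has an extension $F\in W^k_{p,loc}(\mathbf R^2)$ with
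$$\|\nabla^kF\|_{L_p(\mathbf R^2)}\le C\|\nabla^kf\|_{L_p(\Omega)}.$$
Fix $\varphi\in C_0^\infty(B(0,2))$ equal to $1$ near $\overline B(0,1)$. By translation we may consider discs centered at $0$. Let $0<r<R$, and let $\Gamma_t$ be the circle $|y|=t$.

Suppose two points of $\Omega\cap\overline B(0,r)$ lie in different components $\Omega',\Omega''$ of $\Omega\cap B(0,2R)$. Since $\Omega$ is connected, both components meet $\Gamma_t$ for all $r<t<R$. Let $f(y)=\varphi(y/R)$ on $\Omega'$ and $f=0$ on $\Omega\setminus\Omega'$.

On each of these circles, $F=1$ near one arc and $F=0$ near another. Integrating $k$ times along the circle gives $1\le Ct^{k-1}\int_{\Gamma_t}|\nabla^kF|\,ds$ for almost every $t$. By Hölder's inequality and $kp\ge2$,
$$R^{2-kp}\log\frac Rr\le\int_r^Rt^{1-kp}\,dt\le C\|\nabla^kF\|^p_{L_p}\le CR^{2-kp}.$$
Thus $R\le Cr$.

Now suppose two points of $\Omega\setminus B(0,R)$ lie in different components $\Omega',\Omega''$ of $\Omega\setminus\overline B(0,r/2)$. Again both components meet $\Gamma_t$ for all $r<t<R$. Let $f(y)=(1-\varphi(2y/r))\,y_1^{k-1}$ on $\Omega'$ and $f=0$ on $\Omega\setminus\Omega'$.

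Then $\partial_1^{k-1}F$ takes the values $0$ and $(k-1)!$ on arcs of $\Gamma_t$. So $1\le C\int_{\Gamma_t}|\nabla^kF|\,ds$ for almost every $t$. Since $p\le2$,
$$r^{2-p}\log\frac Rr\le\int_r^Rt^{1-p}\,dt\le C\|\nabla^kF\|^p_{L_p}\le Cr^{2-p}.$$
Again $R\le Cr$. Hence $\Omega$ is linearly locally connected. $\Box$
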